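\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\js}{\langle s\rangle}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The Sharp Threshold for the Boussinesq Equations]{On the Sharp Stability
Threshold for the Boussinesq Equations near Couette Flow}
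\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we determine the Sobolev stability threshold of the 2D
Boussinesq equations on $\T\times\R$ near Couette flow and hydrostatic balance
with Richardson number $\alpha\ge0$. If viscosity and thermal diffusivity both
equal $\nu$, the threshold is $\nu^\gamma$ with
$\gamma=\frac16+\frac13\sqrt{(\frac14-\alpha)_+}$. For $\alpha\ge\frac14$ the
exponent is $\frac16$ at every Prandtl number. The best exponents known before
were $\frac13$ for $\alpha>\frac14$ and, for the temperature, $\frac23$ for
$\alpha=0$.

In the first part we prove inviscid damping and enhanced dissipation below the
threshold, using two cancellations in the echo interaction. In the second part
we construct data just above the threshold for which the vorticity becomes large
and the temperature profile overturns.
\end{abstract}
\maketitle
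\tableofcontents

\section{Introduction}

The Boussinesq equations describe an incompressible fluid which is driven by the
buoyancy of a transported temperature. We study them on $\T\times\R$,
$\T=\R/2\pi\Z$, with viscosity $\nu>0$ and thermal diffusivity $\eta>0$:
\begin{align*}
\dt v+v\cdot\nabla v+\nabla p&=\nu\Delta v+\Theta e_2,\qquad \dive v=0,\\
\dt\Theta+v\cdot\nabla\Theta&=\eta\Delta\Theta .
\end{align*}
Couette flow $v=(y,0)$ in hydrostatic balance with $\Theta=\alpha y$ is a
stationary solution, and $\alpha\ge0$ is its Richardson number. Writing
$v=(y,0)+u$ and $\Theta=\alpha y+\theta$ we obtain
\begin{equation}\label{eq:B}
\begin{aligned}
(\dt+y\p_x+u\cdot\nabla)u+u_2e_1+\nabla p&=\nu\Delta u+\theta e_2,
\qquad\dive u=0,\\
(\dt+y\p_x+u\cdot\nabla)\theta+\alpha u_2&=\eta\Delta\theta .
\end{aligned}
\end{equation}
We denote the vorticity of the perturbation by $\omega=\p_xu_2-\p_yu_1$. Smooth
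solutions are global by the classical energy method. The threshold problem asks
for which $\gamma$ data of size $\nu^\gamma$ in a Sobolev space stay close to the
stationary solution as $\nu\downarrow0$.

The earlier works closest to ours are the following.
\begin{itemize}
\item For the Navier--Stokes equations, Bedrossian, Vicol and Wang \cite{BVW}
obtained the exponent $\frac12$. It was lowered to $\frac13$ by Masmoudi and Zhao
\cite{MZ}; see also Wei and Zhang \cite{WZ}.
\item Zillinger \cite{Z} proved nonlinear stability for \eqref{eq:B}. For
$\eta=\nu$ his main theorem requires vorticity of size $\nu^{1/2}$, temperature
of size $\nu^{3/2}$ and $\alpha\lesssim\nu^{11/6}$. A second theorem treats
$\alpha\ge1$ with $\eta>2$.
\item For $\alpha=0$, after work of Deng, Wu and Zhang \cite{DWZ} and of Zhang
and Zi \cite{ZZi}, Niu and Zhao \cite{NZ} reached $\nu^{1/3}$ for the velocity
and $\nu^{2/3}$ for the temperature. See \cite{CJLM,ZZZ} for recent results in
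channels.
\item For $\alpha>\frac14$, Zhai and Zhao \cite{ZZ} obtained the exponent
$\frac12$. Knobel \cite{K} improved it to $\frac13$ for $\eta=\nu$, and Ren and
Wei \cite{RW} for $\nu+\eta<(4-\varepsilon)\sqrt{\alpha\nu\eta}$.
\item Yang and Lin \cite{YL} found the decay rates of the inviscid linearized
problem. For $\alpha>\frac14$ and Gevrey data, Bedrossian, Bianchini, Coti Zelati
and Dolce \cite{BBCD} showed that the associated $t^{1/2}$ growth of the
vorticity persists in the inviscid nonlinear problem.
\end{itemize}
The exponents $\frac13$ and $\frac23$ are those suggested by echo heuristics and
have been regarded as probably optimal \cite{K,NZ}. We know of no earlier
threshold for fixed $0<\alpha\le\frac14$. This article addresses two questions:
\begin{itemize}
\item Do echoes really determine the threshold of the Boussinesq equations?
\item How does the threshold depend on $\alpha$, and what happens above it?
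\end{itemize}

\subsection{Main Results}
Throughout we fix $P\ge1$, assume $P^{-1}\le\eta/\nu\le P$ and set
\[
\mu=\sqrt{(\tfrac14-\alpha)_+}\qquad\text{if }\alpha\neq\tfrac14 .
\]
If $\alpha=\frac14$, then $\mu\in(0,\frac12)$ is an arbitrarily small fixed
number. We write $f_=$ for the $x$-average of $f$ and $f_{\neq}=f-f_=$.

\begin{thm}\label{thm:stab}
Suppose that one of the following holds:
\begin{itemize}
\item[(A)] $\eta=\nu$, $0\le\alpha<\frac14$ and $\gamma=\frac16+\frac\mu3$;
\item[(B)] $\alpha>0$ and $\gamma=\frac16+\mu$.
\end{itemize}
Then there are $N,C,c,\nu_0>0$, depending only on $\alpha,\mu,P$, such that for
$\nu\le\nu_0$ and data with $\dive u_{in}=0$ and
\[
\epsilon:=\|(u_{in},\theta_{in})\|_{H^N}\le\nu^{\gamma}|\log\nu|^{-C}
\]
the solution of \eqref{eq:B} satisfies, for all $t\ge0$,
$\|(u,\theta)_=\|_{H^3}\le C\epsilon$ and
\begin{equation}\label{eq:main}
\|(\omega,\nabla\theta)_{\neq}\|+\langle t\rangle\|(u_1,\theta)_{\neq}\|
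+\langle t\rangle^2\|u_2\|\le C\epsilon\langle t\rangle^{\frac12+\mu}
e^{-c\nu^{1/3}t},
\end{equation}
where the norms in \eqref{eq:main} are those of $L^2\cap L^\infty$. In case (A)
the constants are uniform in the range $0\le\alpha\le|\log\nu|^{-1}$.
\end{thm}

In particular, $\omega$ and $\nabla\theta$ tend to zero as $\nu\downarrow0$,
uniformly in $t,x,y$. For slightly larger data this fails.

\begin{thm}\label{thm:inst}
Let $\alpha\ge0$, $N\in\N$ and let $\nu$ be sufficiently small. There are smooth
data with $\dive u_{in}=0$ and
\[
\|(u_{in},\theta_{in})\|_{H^N}\le
\begin{cases}\nu^{\frac16+\frac\mu3}|\log\nu|^{8},&\alpha\neq\frac14,\\
\nu^{\frac16-3\mu},&\alpha=\frac14,\end{cases}
\]
and a time $t_*\le\nu^{-1/3}$ such that the solution of \eqref{eq:B} satisfies
\[
\|\omega(t_*)\|_{L^\infty}\ge c|\log\nu|,\qquad
\inf\p_y\Theta(t_*)\le-c|\log\nu|,
\]
where $c>0$ does not depend on $\nu$.
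\end{thm}

For fixed $\alpha$ and $\eta/\nu$, let $\gamma_*$ be the infimum of those
$\gamma$ for which there is an $N$ such that
$\sup_t\|(\omega,\nabla\theta)\|_{L^\infty}\to0$ as $\nu\downarrow0$, uniformly
over data of $H^N$ norm at most $\nu^\gamma$. The two theorems give:

\begin{cor}
If $\eta=\nu$, then $\gamma_*=\frac16+\frac13\sqrt{(\frac14-\alpha)_+}$ for every
$\alpha\ge0$. If $\alpha\ge\frac14$, then $\gamma_*=\frac16$ for every value of
$\eta/\nu$.
\end{cor}

\begin{rem}
The results have the following limitations.
\begin{itemize}
\item For $0<\alpha<\frac14$ and $\eta\neq\nu$ we only obtain
$\frac16+\frac\mu3\le\gamma_*\le\frac16+\mu$. Theorem \ref{thm:stab} does not
cover $\alpha=0$, $\eta\neq\nu$, for which we refer to \cite{NZ}.
\item We lose powers of $|\log\nu|$ and make no attempt to optimize $N$. The
results of \cite{Z,NZ,K,RW} have no logarithm and need less regularity, and
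\cite{Z} also allows $\nu$ and $\eta$ of different orders.
\item Theorem \ref{thm:inst} does not describe the flow after it has overturned.
Its data have nonzero temperature, so it says nothing about the threshold of the
Navier--Stokes equations.
\end{itemize}
\end{rem}

The linearized vorticity grows like $\epsilon t^{1/2+\mu}$ until
$t\approx\nu^{-1/3}$. Thus, for $\eta=\nu$, stability holds essentially whenever
the linear theory predicts a small vorticity. Heuristically, two cancellations
keep echoes from imposing a stronger condition.
\begin{itemize}
\item An echo arises when a mode passes its critical time and displaces a second
wave vertically. If $\alpha>0$, then $\alpha u_2$ is essentially minus the
material derivative of $\theta$, so this displacement is subsequently undone. We
exploit this through a good unknown in the sense of Alinhac \cite{A}; compare
\cite{F} for its use with isopycnal coordinates.
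\item For $\alpha<\frac14$ there is a fast and a slow growing branch. Let
$\sigma_\pm=\frac12\pm\mu$. In the inviscid hydrostatic approximation the
quantities $Y_\pm=\theta-\sigma_\pm u_1$ satisfy
\[
(\dt+v\cdot\nabla)Y_\pm=\sigma_\pm\p_x\p_y^{-1}Y_\pm .
\]
Hence the fast branch $Y_+=0$ is invariant under the nonlinear flow. Dissipation
respects this if $\eta=\nu$.
\end{itemize}
The remaining tools are adapted from earlier work. We combine a high order
approximate solution with a linearized estimate, as in \cite{G}; see also the
quasi-linearization in \cite{NZ}. The coordinates following the mean flow come
from \cite{BM}, the decreasing Fourier multipliers from \cite{BVW}, and their
shifted sums from \cite{WZ,K}. Theorem \ref{thm:inst} uses analytic norms in a
slow variable, in the spirit of \cite{CGP}.

The article is structured as follows:
\begin{itemize}
\item Section \ref{sec:lin} treats the linearized problem in the unknowns
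$Y_\pm$.
\item Section \ref{sec:nl} contains the proof of Theorem \ref{thm:stab}.
\item Section \ref{sec:inst} contains the proof of Theorem \ref{thm:inst}.
\end{itemize}

\subsection{Notation}
The Fourier variable is $\kappa=(k,\xi)\in\Z\times\R$, and we identify
multipliers with their symbols. For $k\neq0$ we put $s=-\xi/k$. The operator
$\dt+y\p_x$ acts on the Fourier side as $\dt-k\p_\xi=\dt+\p_s$, which we denote
by a dot. We use
\[
T=\nu^{-1/3},\qquad T_1=T\log T,\qquad \tau=1+\min(t,T\log^2T).
\]
We write $a\lesssim b$ for $a\le Cb$ and $a\la b$ for $a\le C(\log T)^Cb$. In
particular $\nu\tau^3\la1$. The viscosity is always assumed small. From now on
$\|\cdot\|$ is the $L^2$ norm. Finally,
\[
(\mu_1,\mu_2)=\begin{cases}(\mu,0)&\text{in case (A)},\\
(0,\mu)&\text{in case (B)},\end{cases}
\qquad \beta_\pm=\tfrac12\pm\mu_1,\qquad\beta_0=\beta_- .
\]

\section{The Linearized Problem}\label{sec:lin}

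Let $X=(w_1,w_2,\vartheta)$, $\dive w=0$, solve the linearization of
\eqref{eq:B} at zero. The pressure satisfies $\Delta p=\p_y\vartheta-2\p_xw_2$.
For $k\ne0$ we have $\hat w_1=s\hat w_2$ and hence
\begin{equation}\label{eq:w2}
\hat w_2=\js^{-2}(s\hat w_1+\hat w_2).
\end{equation}
Using these relations the system becomes
\begin{equation}\label{eq:lin}
(\dt+y\p_x)X=LX+\nu\mathsf M\Delta X,\qquad\mathsf M=\diag(1,1,\eta/\nu),
\end{equation}
where $L=0$ for $k=0$ and otherwise, omitting hats,
\[
LX=-\frac{s}{\js^2}\begin{pmatrix}w_1-\vartheta\\ \beta_0w_2\\ \alpha w_1
\end{pmatrix}
+\begin{pmatrix}\js^{-4}(sw_1+w_2)\\ \js^{-2}(\vartheta-(2-\beta_0)w_1)\\
-\alpha\js^{-4}(sw_1+w_2)\end{pmatrix}.
\]
This formula also defines $LX$ when $w$ is not divergence free.

For $\alpha\ne\frac14$ let $\sigma_\pm=\frac12\pm\sqrt{\frac14-\alpha}$ be the
possibly complex roots of $\sigma^2-\sigma+\alpha$. For $\alpha=\frac14$ let
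$\sigma_\pm=\frac12\pm i\mu$. To any $X$ we associate $Y=(Y_+,Y_-,Y_0)$ by
\[
Y_\pm=\vartheta-\sigma_\pm w_1,\qquad Y_0=w_2 .
\]
Then $|Y|\approx|X|$, and in these unknowns
\[
L=-\frac s{\js^2}\Sigma+\mathsf C(s).
\]
The rows $\pm$ of $\mathsf C$ are $O(\js^{-3})$ and its row $0$ is $O(\js^{-2})$.
For $\alpha\ne\frac14$ we have $\Sigma=\diag(\sigma_+,\sigma_-,\beta_0)$. For
$\alpha=\frac14$ the upper block contains the additional matrix
$\frac\mu{2i}\left(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right)$, which
has norm $\mu$.

Let $\beta=\diag(\beta_+,\beta_-,\beta_0)$. In all cases $\beta$ commutes with
$\Sigma$, and the Hermitian part of $\Sigma-\beta$ has norm at most $\mu_2$. Since
$2\mu_1\le1$, it follows that for any number $\frac12\le m\le\js$ and any
$Z\in\mathbb C^3$
\begin{equation}\label{eq:L}
\begin{gathered}
\operatorname{Re}\Big(\big(m^\beta Lm^{-\beta}+\tfrac s{\js^2}\beta\big)Z\cdot
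\bar Z\Big)\le\Big(\frac{\mu_2}{\js}+\frac C{\js^2}\Big)|Z|^2,\\
|m^\beta Lm^{-\beta}|\lesssim\js^{-1}.
\end{gathered}
\end{equation}
In this section the choice $(\mu_1,\mu_2)=(0,\mu)$ is admissible for every
$\alpha\ge0$.

\begin{lem}\label{lem:lin}
Let $X$ solve \eqref{eq:lin}, let $k\neq0$, and write
$\hat X(t)=\hat X(t,k,\xi_0-kt)$. For $0\le t_1\le t_2\le T_1$ and
$\tau_i=1+t_i$,
\begin{equation}\label{eq:coarse}
\tau_2^{\frac12-\mu}|\hat X(t_2)|\lesssim
\min\big\{\langle\xi_0\rangle^C,(\tau_2/\tau_1)^{C|\xi_0|}\big\}\,
e^{-c\nu(t_2-t_1)^3}\,\tau_1^{\frac12-\mu}|\hat X(t_1)| .
\end{equation}
In case (A), moreover, for $t\le T_1$,
\begin{equation}\label{eq:fine}
|\hat Y_+(t)|+\tau|\dt\hat Y_+(t)|\la\langle k,\xi_0\rangle^C
\tau^{-\frac12-\mu}|\hat X(0)| .
\end{equation}
\end{lem}

\begin{proof}
Here $s=t-\xi_0/k$. We claim that $Z=\js^\beta\hat Y$ satisfies
\begin{equation}\label{eq:Z}
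|Z(t_2)|\lesssim\exp\Big(\int_{t_1}^{t_2}\frac{\mu_2}{\js}-c\nu k^2\js^2\,dt
\Big)|Z(t_1)| .
\end{equation}
If $\eta=\nu$, this follows from \eqref{eq:L}. Otherwise $\beta=\frac12I$. On the
interval where $\nu k^2\js^3\le R$ the dissipation rate $\nu k^2\js^2$ has
integral at most $2R$, so \eqref{eq:L} again suffices. On the two remaining
intervals we differentiate $\js|\hat X|^2$, and for large $R$ the dissipation
dominates all other terms. This proves \eqref{eq:Z}.

Now take $(\mu_1,\mu_2)=(0,\mu)$ and note that
$\int_{t_1}^{t_2}\js^2dt\ge(t_2-t_1)^3/12$. Both $\js$ and
$s+\js=\exp\int_0^s\langle s'\rangle^{-1}ds'$ are comparable to $\tau$ up to
factors $C\langle\xi_0\rangle^2$. This gives the first bound in
\eqref{eq:coarse}. The second follows from
\[
\Big|\frac s{\js^2}-\frac1\tau\Big|+\Big|\frac1{\js}-\frac1\tau\Big|\lesssim
\frac{|\xi_0|}\tau+\frac1{\tau^2}.
\]
For \eqref{eq:fine} we use \eqref{eq:Z} with $(\mu_1,\mu_2)=(\mu,0)$ and the
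equation
$\dt\hat Y_+=-(\sigma_+s\js^{-2}+\nu k^2\js^2)\hat Y_++O(\js^{-3}|\hat Y|)$.
\end{proof}

\section{The Nonlinear Problem below the Threshold}\label{sec:nl}

The proof of Theorem \ref{thm:stab} rests on two propositions. The first provides
an approximate solution of arbitrarily high order. The second shows that the
equations linearized at this solution lose at most a fixed power of $T$.

Given a phase $\Phi(t,y)$, the \emph{profile} of a function $f$ is
\[
[f](t,z,y)=f(t,z+ty+\Phi(t,y),y).
\]
We fix a large absolute integer $n_0$ and write $f=\cO(a)$ if
$\|[f]\|_{W^{n_0,\infty}}\la a$. Products of such functions behave as expected.
For the phases used below, $\p_x\cO(a)=\cO(a)$ and $\p_y\cO(a)=\cO(\tau a)$ with
$n_0$ lowered by one, which happens only a bounded number of times. We put
\[
\lambda=\epsilon T^{\frac12+\mu},\qquad\lambda_+=\lambda\tau^{-2\mu_1},\qquad
\lambda_-=\lambda_0=\lambda,\qquad\ell=\tau^{1-2\mu_1},\qquad G=T^{2\mu_2}.
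\]
In both cases (A) and (B) we have $\lambda G=\epsilon\nu^{-\gamma}$.

\begin{prop}\label{prop:app}
For each $K\in\N$ there is $N$ with the following property. If $\lambda\le1$,
there is $X^a=(u^a,\theta^a)$ on $[0,T_1]$, with $\dive u^a=0$ and initial value
$(u_{in},\theta_{in})$, which solves \eqref{eq:B} up to a force $F^a$ with
$\|F^a\|_{H^3}\le\epsilon T^{-K}$. For $\Phi=\int_0^tu^a_{1,=}\,dt'$ it satisfies
$\|\p_y\Phi\|_{W^{n_0,\infty}}\la\ell$ and
\begin{equation}\label{eq:app}
\begin{gathered}
\|X^a_=\|_{H^{n_0}}\lesssim\epsilon,\\
\big\|[(\omega^a,\nabla\theta^a,\tau u^a_1,\tau\theta^a,\tau^2u^a_2)_{\neq}]
\big\|_{H^{n_0}}\lesssim\epsilon\tau^{\frac12+\mu}e^{-Kt/T}.
\end{gathered}
\end{equation}
Moreover, with $D_t=\dt+y\p_x+u^a\cdot\nabla$ and $j\in\{+,-,0\}$,
\begin{equation}\label{eq:H}
\begin{gathered}
u^a_{1,\neq}=\cO(\lambda/\tau),\qquad u^a_2=\cO(\lambda/\tau^2),\\
\p_yY^a_j=\cO(\lambda_j),\qquad\p_xY^a_j=\cO(\lambda_j/\tau),\qquad
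D_t\p_yY^a_j=\cO(\lambda_j/\tau).
\end{gathered}
\end{equation}
\end{prop}

For $t\ge T_1$ we let $X^a$ be the evolution of $X^a_=(T_1)$ under
$\dt-\nu\mathsf M\p_y^2$. This is an exact solution of \eqref{eq:B} which does not
depend on $x$. Since $\epsilon\la\lambda_j$ and $\nu\le1/\tau$, it also satisfies
\eqref{eq:H}. The intervals $[0,T_1]$ and $[T_1,\infty)$ are always treated
separately.

The linearization of \eqref{eq:B} at $X^a$, with a force $F$ whose velocity part
is divergence free, is
\begin{equation}\label{eq:LB}
\begin{gathered}
D_tX+w\cdot\nabla X^a=LX+\nu\mathsf M\Delta X+\mathcal P+F,\qquad\dive w=0,\\
\mathcal P=\big(2\nabla\Delta^{-1}\dive(w\cdot\nabla u^a),\,0\big).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:energy}
Let $\lambda G\le(\log T)^{-C_0}$ with $C_0$ sufficiently large. There is a
time-dependent quadratic form $E$ with $T^{-C}\|X\|^2\le E\le T^C\|X\|^2$ such
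that solutions of \eqref{eq:LB} satisfy
\begin{equation}\label{eq:E1}
\frac{dE}{dt}+T^{-C}\|X\|_{H^1}^2\le CrE+T^C\|F\|_{H^{-1}}^2,\qquad
r:=\frac1\tau+\frac1{T\log T}.
\end{equation}
If $t\ge T_1$ and $X=X_{\neq}$, then
\begin{equation}\label{eq:E2}
\frac{dE}{dt}+\frac cTE+T^{-C}\|X\|_{H^1}^2\le T^C\|F\|_{H^{-1}}^2 .
\end{equation}
The constants $C,c$ do not depend on $K$.
\end{prop}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:stab}]
In this proof exponents $C$ do not depend on $K$, which is chosen large at the
end. The difference $X=(u,\theta)-X^a$ solves \eqref{eq:LB} with
$F=-\Pi(\dive(w\otimes X)+F^a)$, where $\Pi$ is the Leray projection on the
velocity part.

\underline{Times $t\le T_1$:} Ladyzhenskaya's inequality gives
\[
\|F\|_{H^{-1}}\lesssim\|X\|\,\|X\|_{H^1}+\epsilon T^{-K}.
\]
As long as $\|X\|$ is below a fixed negative power of $T$, the first term is
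absorbed by the left-hand side of \eqref{eq:E1}. Since $X(0)=0$ and
$\int_0^{T_1}r\,dt\lesssim\log T$, Gronwall's lemma and continuity give
$\|X\|\le\epsilon T^{C-K}$ on $[0,T_1]$.

\underline{Times $t\ge T_1$:} By \eqref{eq:app},
$\|X^a_{\neq}(T_1)\|_{H^3}\le\epsilon T^{C-K}$, so the bound on $X(T_1)$ survives
the change of background. Now $X_{\neq}$ itself solves \eqref{eq:LB}, with
\[
\|F_{\neq}\|_{H^{-1}}\lesssim\|X_{\neq}\|_{L^4}^2
+\|X_=\|_{L^2_y}\|X_{\neq}\|_{L^\infty_yL^2_x}\lesssim\|X\|\,\|X_{\neq}\|_{H^1}.
\]
The average solves $(\dt-\nu\mathsf M\p_y^2)X_==-\Pi\p_y(w_2X_{\neq})_=$, and thus
\[
\frac d{dt}\|X_=\|^2\lesssim\nu^{-1}\|X_{\neq}\|^2\|X_{\neq}\|_{H^1}^2 .
\]
Together with \eqref{eq:E2}, a continuity argument yields
$\|X\|\le\epsilon T^{C-K}$ and $\|X_{\neq}\|\le\epsilon T^{C-K}e^{-ct/T}$. Since
$e^{-T_1/T}=1/T$, these bounds hold for all $t\ge0$.

\underline{Higher norms:} We have $\|X^a\|_{W^{4,\infty}}\le T^C$. As long as
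$\|X\|_{H^3}\le1$, the usual $H^3$ energy estimate reads
\[
\frac d{dt}\|X\|_{H^3}^2+c\nu\|\nabla X\|_{H^3}^2\le T^C\|X\|_{H^3}^2
+\|F^a\|_{H^3}^2 .
\]
Interpolating $H^3$ between $L^2$ and $H^4$ we obtain
\[
\frac d{dt}\|X\|_{H^3}^2+\|X\|_{H^3}^2\le T^C\|X\|^2+\|F^a\|_{H^3}^2 .
\]
For $t\ge T_1$ the same holds for $X_{\neq}$ with $F^a=0$, because
$\|(w\otimes X)_{\neq}\|_{H^3}\lesssim\|X\|_{H^3}\|X_{\neq}\|_{H^3}$. Hence
\[
\|X\|_{H^3}+e^{ct/T}\|X_{\neq}\|_{H^3}\le\epsilon T^{C-K}.
\]
We take $K\ge C+2$ and use $\langle t\rangle^2e^{-ct/2T}\lesssim T^2$. The
theorem then follows from \eqref{eq:app}.
\end{proof}

\subsection{The Approximate Solution}
\begin{proof}[Proof of Proposition \ref{prop:app}]
We write $u=(\bar u,0)+\nabla^\perp\psi$, $\omega=-\bar u_y+f$ and
$\theta=\bar\theta+g$, where $\bar u,\bar\theta$ are the $x$-averages and
$\nabla^\perp=(-\p_y,\p_x)$. We regard $f,g,\psi$ as functions of
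$z=x-ty-\Phi$ and $y$, with $\Phi=\int_0^t\bar u$. Put
\[
B=\p_y\Phi,\quad\p_B=\p_y-(t+B)\p_z,\quad\Delta_B=\p_z^2+\p_B^2,\quad
\{\psi,f\}=\psi_zf_y-\psi_yf_z ,
\]
and let $\Delta_0$ be $\Delta_B$ with $B=0$. For
$V=(f,g,\psi,\bar u,\bar\theta)$, the system \eqref{eq:B} becomes
\begin{align*}
\dt f-\nu\Delta_0f-g_z&=\cN_1:=-\{\psi,f\}_{\neq}+\psi_z\bar u_{yy}
+\nu(\Delta_B-\Delta_0)f,\\
\dt g-\eta\Delta_0g+\alpha\psi_z&=\cN_2:=-\{\psi,g\}_{\neq}-\psi_z\bar\theta_y
+\eta(\Delta_B-\Delta_0)g,\\
\Delta_0\psi-f&=\cN_3:=(\Delta_0-\Delta_B)\psi,\\
\dt\bar u-\nu\bar u_{yy}&=\cN_4:=\p_y(\psi_z\p_B\psi)_=,\\
\dt\bar\theta-\eta\bar\theta_{yy}&=\cN_5:=-\p_y(\psi_zg)_= .
\end{align*}
With $\rho=e^{Kt/T}\tau^{-1/2-\mu}$ we measure unknowns and right-hand sides by
\begin{align*}
\|V\|_m&=\sup_{t\le T_1}\sum_{i=0}^1\Big(\rho\|(\tau\dt)^i(f,\tau g,\tau^2\psi)
\|_{H^m}+\|(\tau\dt)^i(\bar u,\bar\theta)\|_{H^m}\Big),\\
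|F|_m&=\sup_{t\le T_1}\Big(\rho\|(\tau F_1,\tau^2F_2,F_3,\tau\dt F_3)\|_{H^m}
+\tau\|(F_4,F_5)\|_{H^m}\Big).
\end{align*}

Let $\mathcal KF$ solve the linear system on the left with right-hand side $F$
and with $f,g,\bar u,\bar\theta$ initially zero. On nonzero modes
$\tau^2\Delta_0^{-1}$ is bounded with a loss of two derivatives. Thus $F_3$ enters
the second equation as a force of size $\tau^{-2}F_3$. We apply Duhamel's
formula, the first bound in \eqref{eq:coarse}, and
\[
e^{-c\nu(t_2-t_1)^3}\lesssim e^{-K(t_2-t_1)/T},\qquad
\int_0^{T_1}\frac{dt}\tau\lesssim\log T .
\]
The time derivatives are read off from the equations. For a fixed $d$ this gives
\[
\|\mathcal KF\|_m\la|F|_{m+d}.
\]
Likewise, the solution $V^0$ of the homogeneous linear system with the given data
satisfies $\|V^0\|_{N-d}\la\epsilon$. No logarithm is needed for its terms with
$i=0$.

Next, $\|(B,\tau\dt B)\|_{H^{m-1}}\lesssim\tau\|V\|_m$ and
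\[
\Delta_B-\Delta_0=-2B\p_z(\p_y-t\p_z)-B_y\p_z+B^2\p_z^2 .
\]
We also have $\tau\|\psi\|_{H^m}\le\tau^{\mu-1/2}\|V\|_m\le\|V\|_m$ and
$\nu\tau^3\la1$. The terms $\tau\cN_4$ and $\tau\cN_5$ carry the factor
$\tau^{2\mu-1}\le1$. As $H^m$ is an algebra for $m\ge2$, inspection of the five
expressions gives
\[
|\cN(V)-\cN(V')|_m\la(\|V\|_{m+d}+\|V'\|_{m+d})\|V-V'\|_{m+d}
\]
whenever $\|V\|_{m+d},\|V'\|_{m+d}\le1$.

Define $V^{j+1}=V^0+\mathcal K\cN(V^j)$. By induction,
$\|V^{j+1}-V^j\|_{N-2d(j+2)}\la\epsilon^{j+2}$. Fix $J$, take $N$ large and let
$V=V^J$. In any prescribed norm $\|\cdot\|_m$ we then have
$\|V-V^0\|_m\la\epsilon^2$. Moreover, $V$ solves the system up to the error
$e=\cN(V^{J-1})-\cN(V^J)$, and $|e|_m\la\epsilon^{J+2}$.

We set $u^a=(\bar u,0)+\nabla^\perp\psi$ and $\theta^a=\bar\theta+g$. Then
$[\omega^a_{\neq}]=f+e_3$, and $|e|_m$ controls $\dt e_3$ as well. Since $B=0$ at
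$t=0$, the initial data are attained. Returning to the variables $x,y$ costs a
fixed power of $T$ in $H^3$, and $\epsilon\le T^{-1/2}$. So the bound on $F^a$
holds for large $J$. The bounds \eqref{eq:app} follow from those for $V^0$ and
$V-V^0$. Furthermore $\epsilon\tau^{2\mu}\la1$, so that
$\|B\|_{W^{n_0,\infty}}\lesssim\epsilon\tau\la\ell$.

It remains to check \eqref{eq:H}. The profiles $[Y^a_{j,\neq}]$ and
$\tau\dt[Y^a_{j,\neq}]$ have size $\la\epsilon\tau^{\mu-1/2}\la\lambda/\tau$. They
differ from those of the linear solution by $\la\epsilon^2\tau^{\mu-1/2}$. In
case (A), \eqref{eq:fine} and $\epsilon\tau^{2\mu}\la1$ therefore improve the
bound for $j=+$ to $\epsilon\tau^{-1/2-\mu}\la\lambda_+/\tau$. The averages and
their $\tau\dt$ derivatives have size $\la\epsilon\la\lambda_j$. On profiles,
$\p_y$ acts as $\p_B$ and $D_t$ acts as $\dt+\{\psi,\cdot\}$, with $\psi$ of size
$\la\lambda/\tau^2$. Since $[\dt,\p_B]=-(1+\bar u_y)\p_z$, we obtain \eqref{eq:H}.
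\end{proof}

\subsection{The Multipliers}
We put
\[
\varrho=\frac1\tau+\frac{|k|}{|\kappa|},\qquad
\chi=\frac{\nu|\kappa|^2}{\nu|\kappa|^2+\varrho},\qquad S=(\nu k^2)^{-1/3},
\qquad\delta=\frac1{\log T}.
\]
For $k=0$ we set $\varrho=1/\tau$ and read all terms involving $s$ or $S$ as
zero. For $k\neq0$ we have $\varrho=\tau^{-1}+\js^{-1}$ and
$\nu|\kappa|^2=\js^2/S^3$. With a constant $K_1$ to be chosen, let
\[
h_0=\frac{\mu_2+\delta}{\js}+\frac{K_1}{\js^2}+\frac{K_1S}{S^2+\js^2},\qquad
h_1=\frac{|k|}{|\kappa|+\ell}=\frac1{\js+\ell/|k|}.
\]
Let $\varphi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on
$[-1,1]$ and supported in $[-2,2]$. Define $\Gamma_i=0$ for $k=0$ and otherwise
\[
\Gamma_i(t,k,\xi)=\varphi(s/\tau)\int_{-2\tau}^sh_i(t,k,s')\,ds',\qquad i=0,1 .
\]
Finally, with sums over integers $|m|\le T^{1/4}$, let
\begin{gather*}
\Gamma=\Gamma_0+\delta\sum_m\langle m\rangle^{-2}\Gamma_1(t,k+m,\xi-mt),\\
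\cD=\varrho+\sum_m\langle m\rangle^{-2}h_1(t,k+m,\xi-mt),\\
A=\diag(A_+,A_-,A_0),\qquad A_j=e^{-\Gamma}\varrho^{-\beta_j}.
\end{gather*}
A prime on a symbol means that it is evaluated at $\kappa'=(k',\xi')$.

\begin{lem}\label{lem:mult}
We have $G^{-1}\la e^{-\Gamma}\le1$ and
\begin{gather}
\dot\Gamma\ge\frac{\mu_2}{\js}+\frac{K_1}{\js^2}+\frac{K_1S}{S^2+\js^2}
+\delta\cD-Cr,\label{eq:ghost}\\
|k\p_\xi\log A_j|+|k\p_\xi\chi|\la T^{1/4}\cD .\label{eq:dxi}
\end{gather}
If $t\le T_1$, $n\ge1$, $|k-k'|\le n$, $|\xi-\xi'|\le n\tau$ and
$|\kappa|\ge Cn\tau$, then
\begin{equation}\label{eq:lip}
|\log A_j'-\log A_j|+|\log\varrho'-\log\varrho|+|\chi'-\chi|\la n\tau/|\kappa| .
\end{equation}
\end{lem}

\begin{proof}
We have $0\le\Gamma_0\le2\mu_2\log T+C\log\log T$ and
$0\le\Gamma_1\lesssim\log T$, which gives the first claim. Next, with $\varphi$
and $\varphi'$ evaluated at $s/\tau$,
\[
\dot\Gamma_i=\varphi h_i+\varphi\Big(2\dot\tau\,h_i|_{s=-2\tau}
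+\int_{-2\tau}^s\dt h_i\Big)
+\varphi'\,\frac{\tau-s\dot\tau}{\tau^2}\int_{-2\tau}^sh_i .
\]
Since $h_i\lesssim\js^{-1}$, we have $\varphi h_i\ge h_i-C/\tau$. Also
$\dt h_0=0$ and $\int|\dt h_1|\,ds\le2\dot\ell/\ell\le2/\tau$. The last term is
nonnegative if $\dot\tau=1$. If $\dot\tau=0$, it is at least
$-C\tau^{-1}\log T\ge-Cr$. Thus $\dot\Gamma_i\ge h_i-Cr$. The shift
$(k,\xi)\mapsto(k+m,\xi-mt)$ commutes with the dot derivative, so
\eqref{eq:ghost} follows.

In the variables $(k,s)$, with $k$ regarded as real, we have
\[
|\p_s\Gamma_i|\le h_i+C\tau^{-1}\log T,\qquad|k\p_k\Gamma_i|\lesssim\log T .
\]
In the variables $(k,\xi)$ we have $|\p_\xi\log\varrho|\le1/|\kappa|$ and
$|\p_k\log\varrho|\le\tau/|\kappa|$. The derivatives of $\chi$ obey the same
bounds up to a constant. Now \eqref{eq:dxi} follows, because
$|k|/|k+m|\le1+|m|\lesssim T^{1/4}$ for $k+m\ne0$.

On the support of $\Gamma_i$ we have $|\kappa|\le3|k|\tau$. Hence, for
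$|\kappa|\ge10\tau$,
\[
|\p_\xi\Gamma_i|\la1/|\kappa|,\qquad|\p_k\Gamma_i|\la1/|k|\lesssim\tau/|\kappa| .
\]
This proves \eqref{eq:lip} for all contributions except the shifted terms with
$|m|>|\kappa|/(4\tau)$. Those are bounded in total by
$C\sum_{|m|>|\kappa|/4\tau}\langle m\rangle^{-2}\lesssim\tau/|\kappa|$.
\end{proof}

The Fourier transform of a coefficient $c=\cO(1)$ need not have a small $L^1$
norm, because of the phase $\Phi$. We therefore decompose $c$ into pieces which
are controlled in $L^\infty$. Put $\ell_0=1$ and $\ell_l=\ell$ for $l\neq0$. We
call $\kappa,\kappa'$ \emph{$n$-connected} if, with $l=k'-k$,
\[
|l|\le n,\qquad|\xi'-\xi+lt|\le Cn\ell_l .
\]
For $t\ge T_1$ the coefficients do not depend on $x$, and only $l=0$ is
considered.

\begin{lem}\label{lem:schur}
Let $c=\cO(1)$. Let $b_1,b_2$ be symbols with
$|b_1(\kappa')b_2(\kappa)|\la n^CM$ for all $n\ge1$ and all $n$-connected pairs,
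where the power of $n$ is an absolute constant. Then the operator $b_1\,c\,b_2$
has norm $\la M$ on $L^2$.
\end{lem}

\begin{proof}
Write $c=\sum_le^{il(x-ty)}c_l(y)$. Here $c_l$ is $e^{-il\Phi}$ times the $l$-th
Fourier coefficient of $[c]$. The bound on $\p_y\Phi$ gives
\[
\|\p_y^ic_l\|_{L^\infty}\la\langle l\rangle^{2i-n_0}\ell_l^i\qquad(i\le n_0).
\]
We cut $c_l$ smoothly into frequency intervals of length $2\ell_l$ centered at
$m\ell_l$, $m\in\Z$. This gives $c=\sum c_{l,m}$, where $c_{l,m}$ has spectrum in
$\{l\}\times\{|\xi+lt-m\ell_l|\le\ell_l\}$ and
\[
\|c_{l,m}\|_{L^\infty}\la n^{-n_0/4},\qquad n=1+|l|+|m| .
\]
Partition $\Z\times\R$ into blocks $Q=\{k\}\times I$ with $|I|=\ell_l$.
Multiplication by $c_{l,m}$ couples each block $Q$ to a bounded number of blocks
$Q'$, and conversely. All pairs in $Q\times Q'$ are $n$-connected. The part of
$b_1c_{l,m}b_2$ from $Q$ to $Q'$ has norm at most
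$\|c_{l,m}\|_{L^\infty}\sup_{Q'}|b_1|\sup_Q|b_2|$. We sum over blocks by the
Cauchy--Schwarz inequality, and then over $l,m$.
\end{proof}

The next lemma is the reason for the shifted terms in $\cD$.

\begin{lem}\label{lem:key}
Let $\kappa,\kappa'$ be $n$-connected. If $l=0$, $k=0$ or $|\kappa|\ge\tau$, then
$\varrho\lesssim n\varrho'$. In all cases,
\begin{equation}\label{eq:key}
\varrho^{b}\varrho'^{\,1-b}\la n^C\sqrt{\cD\cD'}\qquad
\text{for }\beta_-\le b\le\beta_+ .
\end{equation}
\end{lem}

\begin{proof}
The first claim is trivial for $k=0$. In the other two cases
$|\kappa'|\lesssim n|\kappa|$. We conclude using $k=k'$ if $l=0$, and
$|k|\le|k'|+n$ if $|\kappa|\ge\tau$.

For \eqref{eq:key} we may assume $\varrho\ge\varrho'$ by symmetry. Since
$\varrho\le\cD$, it suffices to show that
\begin{equation}\label{eq:key2}
\varrho^{2\mu_1}\varrho'^{\,1-2\mu_1}\la n^C\cD' .
\end{equation}
We have $\varrho'\le\cD'$ and $\varrho\le2\tau\varrho'$. So \eqref{eq:key2} holds
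if $\varrho\lesssim n\varrho'$, and also if $\tau^{2\mu_1}=\tau/\ell\la n^4$. We
may therefore assume
\[
k\ne0,\qquad0<|l|\le T^{1/4},\qquad|\kappa|\le\tau,\qquad n\ell\le c\tau
\]
with a small $c$. The term $m=-l$ in $\cD'$ then gives
\[
\cD'\gtrsim n^{-3}\frac{|k|}{|\kappa|+\ell}.
\]
If $|\kappa|\ge\ell$, this is $\gtrsim n^{-3}\varrho$, and \eqref{eq:key2}
follows. If $|\kappa|\le\ell$, then $|\xi'|\ge t-Cn\ell\gtrsim\tau$, and so
$\varrho'\lesssim n|k|/\tau$. The left-hand side of \eqref{eq:key2} is then
$\lesssim n|k|\tau^{2\mu_1-1}=n|k|/\ell\lesssim n^4\cD'$.
\end{proof}

\subsection{The Good Unknown and the Energy Estimate}
\begin{proof}[Proof of Proposition \ref{prop:energy}]
We first assume that $\alpha>0$ is fixed. The range
$0\le\alpha\le|\log\nu|^{-1}$ of case (A) is treated at the end.

\underline{The good unknown:} By \eqref{eq:H},
$\Theta^a_y=\alpha+\p_y\theta^a\ge\alpha/2$ and $1/\Theta^a_y=\cO(1)$. Let
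\[
\zeta=\vartheta/\Theta^a_y,\qquad\tilde X=X-\zeta\,\p_yX^a .
\]
The third component of $\tilde X$ is $\alpha\zeta$. Hence $\zeta$ and the
components of $X$ are combinations of the $\tilde Y_i$ with coefficients
$\cO(1)$, and $|X|\approx|\tilde X|$. The temperature equation in \eqref{eq:LB}
says that
\[
D_t\zeta+w_2=(\Theta^a_y)^{-1}\big(\eta\Delta\vartheta+F_3-w_1\p_x\theta^a
-\zeta D_t\p_y\theta^a\big).
\]
Thus the term $w_2\p_yX^a$, which causes the echoes, drops out. We obtain
\begin{equation}\label{eq:good}
D_t\tilde X=L\tilde X+\nu\mathsf M\Delta\tilde X+R+R_\nu+\tilde F,
\end{equation}
where
\begin{align*}
R&=L(\zeta\p_yX^a)+\mathcal P-w_1\p_xX^a-\zeta D_t\p_yX^a
+\frac{w_1\p_x\theta^a+\zeta D_t\p_y\theta^a}{\Theta^a_y}\,\p_yX^a,\\
R_\nu&=\nu\mathsf M\Delta(\zeta\p_yX^a)-\frac{\eta\Delta\vartheta}{\Theta^a_y}\,
\p_yX^a,\qquad\qquad\tilde F=F-\frac{F_3}{\Theta^a_y}\,\p_yX^a .
\end{align*}
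We define
\[
Z=A\tilde Y,\qquad E=\|Z\|^2+K_0\|\chi^{1/2}A_-\tilde X\|^2 .
\]
If $\eta=\nu$ we take $K_0=0$. Otherwise we are in case (B), all $A_j$ coincide,
and $K_0$ is a large constant. In either case $E\approx\|Z\|^2$.

\underline{The linear terms:} We first collect the contributions to $dE/dt$ of
$\dt+y\p_x$, $L$ and the dissipation. Direct computation gives
$-\dot\varrho/\varrho=s\js^{-2}+O(1/\tau)$. By \eqref{eq:L} with $m=1/\varrho$,
the contribution of $\|Z\|^2$ at each frequency is at most
\[
2\Big(-\dot\Gamma+\frac{\mu_2}{\js}+\frac C{\js^2}+\frac C\tau\Big)|\hat Z|^2
-2\nu|\kappa|^2\operatorname{Re}(\mathsf M\hat Z\cdot\overline{\hat Z}),
\]
with $\mathsf M$ expressed in the unknowns $Y$.

If $\eta\ne\nu$, the last term may have the wrong sign. Since
$|\dot\chi|\lesssim\varrho\chi$, the second part of $E$ contributes at most
\[
K_0\chi\big(C\varrho-2\dot\Gamma-2P^{-1}\nu|\kappa|^2\big)
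|A_-\hat{\tilde X}|^2 ,
\]
and $-\dot\Gamma\lesssim r$. Note that
\[
\nu|\kappa|^2(1-\chi)=\varrho\chi\le\min(\nu|\kappa|^2,\varrho)\le\frac1\tau
+\frac1S .
\]
For large $K_0$, the dissipative terms and the term $C\varrho\chi$ therefore add
up to at most $(-2\nu|\kappa|^2+C/\tau+C/S)|\hat Z|^2$, with $C$ independent of
$K_1$. For $k\ne0$ we have $1/T\le1/S$. For large $K_1$, distinguishing whether
$\js^2\ge(C+1)S^2$ or not,
\[
\frac{C+1}S\le\nu|\kappa|^2+\frac{K_1S}{S^2+\js^2}.
\]
We fix such a $K_1$, large enough to absorb $C\js^{-2}$ as well. By
\eqref{eq:ghost} the linear terms contribute at most
\begin{equation}\label{eq:linpart}
-\delta\|\cD^{1/2}Z\|^2-\nu\|\nabla Z\|^2-T^{-1}\|Z_{\neq}\|^2+CrE .
\end{equation}
Let $\cD_\nu=\cD+\nu|\kappa|^2$. We now show that the contributions of $R$,
$R_\nu$ and $u^a\cdot\nabla$ are all
\begin{equation}\label{eq:goal}
\la\lambda G\,\|\cD_\nu^{1/2}Z\|^2 .
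\end{equation}

\underline{Estimating $R$:} Let $R_j$ denote the components in the unknowns $Y$.
Since $\tau^{-1}\le\varrho\le2$, we have
\begin{equation}\label{eq:gain}
\lambda_jA_j\le\lambda A_-,\qquad\varrho A_j\lesssim A_-\lesssim A_j .
\end{equation}
The first inequality is where the smallness of $Y_+^a$ enters. We claim that
$A_jR_j$ is a finite sum of terms
\[
b\,(c\,\tilde Y_i),\qquad c=\cO(1),\qquad|b|\lesssim\lambda\varrho A_- .
\]
\begin{itemize}
\item For $L(\zeta\p_yX^a)$, \eqref{eq:L} gives $A_j|L_{ji}|\lesssim\varrho A_i$.
The coefficient $\p_yY^a_i$ is $\cO(\lambda_i)$, so \eqref{eq:gain} applies.
\item The last three terms of $R_j$ have coefficients $\cO(\lambda_j/\tau)$, and
$1/\tau\le\varrho$.
\item For the pressure, $\nabla u^a_1=\cO(\lambda)$ and
$\nabla u_2^a=\cO(\lambda/\tau)$. Thus the symbols in $\mathcal P_1$ are
$\lesssim\lambda(\varrho^2+\varrho/\tau)\lesssim\lambda\varrho^2$, and those in
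$\mathcal P_2$ are $\lesssim\lambda(\varrho+1/\tau)\lesssim\lambda\varrho$. Only
$\mathcal P_1$ occurs in the rows $\pm$, and $A_0=A_-$. So \eqref{eq:gain} applies
again.
\end{itemize}
For an $n$-connected pair, \eqref{eq:key} gives
\begin{equation}\label{eq:kernel}
\lambda\varrho'\frac{A_-'}{A_-}\la\lambda G\,\varrho'^{\,\beta_+}\varrho^{\beta_-}
\la n^C\lambda G\sqrt{\cD\cD'} .
\end{equation}
Lemma \ref{lem:schur} yields
$\|\cD^{-1/2}A_jR_j\|\la\lambda G\|\cD^{1/2}Z\|$, which proves \eqref{eq:goal} for
$R$.

\underline{Estimating $R_\nu$:} Either $\mathsf M=I$ or all $\lambda_j$ are equal.
So the $j$-th component of $R_\nu$ is a sum of terms
$\nu\lambda_j\tau^{2-|a|}c\,\p^a\tilde Y_i$ with $|a|\le2$ and $c=\cO(1)$. Put
$q=|\kappa|+\tau$. By \eqref{eq:gain} and Lemma \ref{lem:schur} it suffices to
show that
\[
\nu q^2A_-'/A_-\la n^CG\sqrt{\cD_\nu\cD_\nu'} .
\]
If $|\kappa|\le\tau$, then $\nu q^2\la1/\tau\le\varrho'$ and \eqref{eq:kernel}
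applies. If $|\kappa|\ge\tau$, then $A_-'/A_-\la nG$ by Lemma \ref{lem:key}. We
conclude using $q\lesssim nq'$ and $\nu q^2\la\cD_\nu$.

\underline{Estimating the transport by $u^a_=$:} The operator $u^a\cdot\nabla$ is
skew-adjoint. Its contribution is therefore a sum of terms
$\langle[a,u^a\cdot\nabla]f,f\rangle$. Here either $a=A_j^2$ and $f=\tilde Y_j$,
or, in case (B), $a=\chi A_j^2$ and $f$ is a component of $\tilde X$.

For $u^a_=\cdot\nabla=\bar u\,\p_x$ we have $k'=k$. The symbols $\varrho$ and
$\cD$ change by at most a factor $C\langle\xi'-\xi\rangle$ between $\xi$ and
$\xi'$. Using $|x-x^{-1}|\le2|\log x|\max(x,x^{-1})$ with $x=A_j'/A_j$, and
\eqref{eq:dxi}, we obtain
\[
|k|\,\frac{|a'-a|}{A_jA_j'}\la GT^{1/4}\langle\xi'-\xi\rangle^C\sqrt{\cD\cD'} .
\]
Since $\|\bar u\|_{H^{n_0}}\lesssim\epsilon\le\lambda T^{-1/2}$, Young's
inequality gives \eqref{eq:goal}.

\underline{Estimating the transport by $u^a_{\neq}$:} This term occurs only for
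$t\le T_1$. By \eqref{eq:H},
\[
u^a_{\neq}\cdot\nabla=\frac\lambda\tau\big(c_1\p_x+c_2\tau^{-1}\p_y\big),\qquad
c_1,c_2=\cO(1),
\]
and $|k|+|\xi|/\tau\le\varrho|\kappa|$. We decompose $c_1,c_2$ as in the proof of
Lemma \ref{lem:schur} and consider a pair of coupled blocks $Q,Q'$.

Suppose first that $|\kappa|\ge n\tau(\log T)^{C}$ on $Q$, with $C$ large. By
\eqref{eq:lip}, $A_j$ and $\varrho$ are constant up to bounded factors on
$Q\cup Q'$, and the oscillation of $a$ there is $\la A_j^2n\tau/|\kappa|$.
Subtracting a constant from $a$ does not change the commutator. So this pair
contributes, up to logarithms and the factor $\|c_{l,m}\|_{L^\infty}$, at most
\[
\frac\lambda\tau\,\varrho|\kappa|\,\frac{n\tau}{|\kappa|}\,
\|\hat Z\|_{L^2(Q)}\|\hat Z\|_{L^2(Q')}\lesssim
n\lambda\|\cD^{1/2}\hat Z\|_{L^2(Q)}\|\cD^{1/2}\hat Z\|_{L^2(Q')} .
\]

On the other pairs $|\kappa|+|\kappa'|\la n\tau$, and hence
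\[
\frac{\varrho|\kappa|}\tau=\frac{|k|}\tau+\frac{|\kappa|}{\tau^2}\la
n^C\min(\varrho,\varrho').
\]
We estimate the two terms of the commutator separately. By \eqref{eq:key} their
weights are
\[
\la n^C\lambda\min(\varrho,\varrho')\Big(\frac{A_j'}{A_j}+\frac{A_j}{A_j'}\Big)
\la n^C\lambda G\max(\varrho,\varrho')^{\beta_+}\min(\varrho,\varrho')^{\beta_-}
\la n^C\lambda G\sqrt{\cD\cD'} .
\]
Summing as in Lemma \ref{lem:schur} gives \eqref{eq:goal}.

\underline{Conclusion:} For $C_0$ large, \eqref{eq:goal} is absorbed by half of
the first two terms in \eqref{eq:linpart}. The force contributes at most
$T^C\|F\|_{H^{-1}}\|Z\|_{H^1}$, and $\|X\|_{H^1}\le T^C\|Z\|_{H^1}$. Since
$r\ge T^{-2}$, Young's inequality gives \eqref{eq:E1}. If $t\ge T_1$ and
$X=X_{\neq}$, then $Z=Z_{\neq}$ and $r\le2/(T\log T)$. So $CrE$ is absorbed by
$T^{-1}\|Z\|^2$, and we obtain \eqref{eq:E2}. The constants in \eqref{eq:linpart}
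do not depend on $X^a$, and hence not on $K$.

\underline{Weak stratification:} In case (A) with $0\le\alpha\le|\log\nu|^{-1}$ we
take $\tilde X=X$. Then \eqref{eq:good} holds with $R_\nu=0$, $\tilde F=F$ and
\[
R=\mathcal P-w_1\p_xX^a-w_2\p_yX^a .
\]
Only the last term is new. Here $\beta_-\le2\alpha$, so that
$\varrho^{\beta_-}\approx1$, and $|\hat w_2|\le\varrho|\hat w|$ by \eqref{eq:w2}.
By \eqref{eq:gain} and \eqref{eq:key}, the weight to be inserted in Lemma
\ref{lem:schur} is
\[
\lambda\varrho\,A_-'/A_-\la\lambda\varrho^{\beta_+}\varrho'^{\,\beta_-}\la
n^C\lambda\sqrt{\cD\cD'} .
\]
The rest of the proof is unchanged. No constant, here or in Proposition
\ref{prop:app}, degenerates as $\alpha\downarrow0$.
\end{proof}

\section{From Growth to Overturning}\label{sec:inst}

A single sheared plane wave solves \eqref{eq:B} exactly, but it does not have
finite energy. We give it a wide envelope and show that the solution follows the
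linear evolution even after the vorticity has become large. The estimates of
Section \ref{sec:nl} are not available in this regime, so we use analytic norms.

\begin{proof}[Proof of Theorem \ref{thm:inst}]
Let $\mu_*=\sqrt{(\frac14-\alpha)_+}$, so that $\mu_*=\mu$ unless
$\alpha=\frac14$. Put
\[
\Lambda=T^{\mu-\mu_*}\log T,\qquad t_*=T/\Lambda,\qquad
a=\Lambda t_*^{-\frac12-\mu_*},\qquad b=\Lambda^{-10}.
\]
Then $at_*^{1/2+\mu}\le\Lambda^2$. In this proof $(k,\xi)$ is dual to
$(x-ty,y)$, and $0\le t\le t_*$.

\underline{The data:} Without dissipation, the linearized equations at $k=1$
reduce to $i\hat\theta=\dt\hat\omega$ and
\[
(1+s^2)\p_s^2\hat\omega+\alpha\hat\omega=0,\qquad s=t-\xi .
\]
Let $\sigma=\frac12+\sqrt{\frac14-\alpha}\in\mathbb C$. This equation has a
solution $\omega_*$ on $\R$ which for $s>1$ is given by a Frobenius series
$s^\sigma(1+c_1s^{-2}+\dots)$. Indeed, none of the numbers $\sigma-2n$, $n\ge1$,
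is a root of the indicial equation. Thus $\omega_*\sim s^\sigma$ and
$\omega_*'\sim\sigma s^{\sigma-1}$, with $\operatorname{Re}\sigma=\frac12+\mu_*$.

Let $0\le\phi\in C_c^\infty(-1,1)$ have integral one. We prescribe
\[
(\hat\omega_{in},i\hat\theta_{in})(1,\xi)=a\,b^{-1}\phi(\xi/b)\,
(\omega_*,\omega_*')(-\xi).
\]
The modes $k=-1$ are determined by the data being real, and all other modes
vanish. The $H^N$ norm of the data is
$\lesssim ab^{-1/2}\le\Lambda^7T^{-1/2-\mu_*}$, which gives the stated bounds.

At $t=t_*$ and $y=0$, the vorticity and $-\p_y\theta$ of the inviscid linear
solution are, up to a normalizing constant,
\[
a\operatorname{Re}\big(e^{ix}t_*^\sigma(1+o(1))\big)\qquad\text{and}\qquad
a\operatorname{Re}\big(e^{ix}\sigma t_*^\sigma(1+o(1))\big).
\]
Both have maxima in $x$ comparable to $\Lambda$.

Let $X_{lin}$ be the linear solution with dissipation. By Duhamel's formula and
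\eqref{eq:coarse}, the gradients of the two linear solutions differ in $L^\infty$
by
\[
\lesssim at_*^{\frac12+\mu}\,\nu t_*^3\le\Lambda^{-1}.
\]
It therefore suffices to show that $X=(u,\theta)$ satisfies
\begin{equation}\label{eq:close}
\|\nabla(X-X_{lin})(t_*)\|_{L^\infty}\lesssim1 .
\end{equation}

\underline{The norm:} Let
\[
\Xi=1+|k|+\frac{|\xi|}b,\qquad
m=\begin{cases}\tau^{\frac12-\mu},&k\neq0,\\
b^{-\frac12}t_*^{\frac12-\mu},&k=0,\end{cases}\qquad
W=m\,\Xi\,(T^2/\tau)^{\Xi/\log T},
\]
and
\[
\|X\|_*=\Big\|\sup_tW|\hat X|\Big\|_{L^1_{k,\xi}}
+\Big\|\int_0^{t_*}\frac{\Xi}{\tau\log T}W|\hat X|\,dt\Big\|_{L^1_{k,\xi}} .
\]
We have $|\xi|\le b\,\Xi$ and $b\log T\ll1$. By the second bound in
\eqref{eq:coarse}, solutions of \eqref{eq:lin} satisfy
\[
(W|\hat X|)(t_2)\lesssim(\tau_1/\tau_2)^{\Xi/(2\log T)}(W|\hat X|)(t_1).
\]
For $k=0$ this is clear from the heat equation. Consequently
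$\|X_{lin}\|_*\lesssim a$, and the Duhamel integral of a force $F$ has
$\|\cdot\|_*$ norm $\lesssim\|W\hat F\|_{L^1_{t,k,\xi}}$.

\underline{The nonlinearity:} Consider $u\cdot\nabla X'$, with the divergence free
velocity $u$ of $X$ at frequency $(k,\xi)$ and $X'$ at frequency $(k',\xi')$. A
double prime refers to the sum of these frequencies, so $\Xi''\le\Xi+\Xi'$.

If $k\ne0$, the symbol of $u\cdot\nabla$ has modulus
\[
\frac{|k\xi'-k'\xi|}{|(k,\xi-kt)|}\,|\hat u|\le(|\xi'|+|k'||\xi|)|\hat u|\le
2b\,\Xi\,\Xi'|\hat u| .
\]
Moreover, $m''/(mm')\lesssim b^{-1/2}t_*^{1/2+\mu}/\tau$, the worst case being
$k''=0$. If $k=0$, the symbol is at most $\Xi'|\hat u|$, and
\[
\frac{m''}{mm'}=b^{\frac12}t_*^{\mu-\frac12}\lesssim
b^{\frac12}t_*^{\frac12+\mu}/\tau .
\]
In both cases the weighted integrand of the convolution is
\[
\lesssim b^{\frac12}t_*^{\frac12+\mu}\,\frac{\Xi+\Xi'}\tau\,(W|\hat X|)\,
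(W'|\hat X'|).
\]
The Leray projection is bounded at each frequency. Hence the Duhamel integral of
$\Pi(u\cdot\nabla X')$ has norm
\[
\lesssim M\|X\|_*\|X'\|_*,\qquad M=b^{\frac12}t_*^{\frac12+\mu}\log T .
\]

Since $Ma\le\Lambda^{-2}$, the contraction principle yields a mild solution with
$\|X-X_{lin}\|_*\lesssim Ma^2$. It coincides with the smooth solution. Indeed,
mild solutions whose Fourier transforms are bounded in $L^1$ are unique, because
on $[0,t_*]$ the linear evolution gains one derivative at the cost of a factor
$C_\nu(t_2-t_1)^{-1/2}$. Finally, $|(k,\xi-kt)|\lesssim\tau\Xi$, and so
\[
\|\nabla(X-X_{lin})(t_*)\|_{L^\infty}\lesssim t_*^{\frac12+\mu}Ma^2\le
b^{\frac12}\Lambda^5=1 .
\]
This is \eqref{eq:close}. As $\Lambda\ge\frac13|\log\nu|$ and
$\p_y\Theta=\alpha+\p_y\theta$, the theorem follows.
\end{proof}

\end{document}
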